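\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage,hyperref,enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}
\setlist{nosep}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\bE}{\mathbb{E}}
\DeclareMathOperator{\bP}{\mathbb{P}}
\def\eps{{\varepsilon}}
\def\bN{{\mathbb{N}}}
\def\bR{{\mathbb{R}}}
\def\bZ{{\mathbb{Z}}}
\def\cN{{\mathcal{N}}}
\def\cP{{\mathcal{P}}}

\title{Exponential mixing implies the almost sure invariance principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

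\begin{document}

\maketitle

\begin{abstract}
  Consider an SRB measure of a $C^{1+\alpha}$ diffeomorphism, or an absolutely
  continuous invariant measure of a $C^{1+\alpha}$ map. We show that if two-point
  correlations of smooth functions decay exponentially, then the Birkhoff sums of every
  centered vector-valued H\"older observable stay within $o(\sqrt{n\log\log n})$ of a
  Brownian motion, almost surely. In particular they obey the functional law of the
  iterated logarithm. We assume no Young tower, spectral gap or multiple mixing,
  and zero Lyapunov exponents are allowed.

  The proof models a set of orbits of positive measure by a Markov chain whose time
  steps grow to infinity. For general exponentially mixing measures the result is false,
  even for an observable which satisfies the central limit theorem.
\end{abstract}

\section{Introduction}

\begin{definition}
  An $\bR^D$-valued process $(X_n)_{n\ge0}$ satisfies the \emph{almost sure invariance
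  principle} (ASIP) with covariance $\Sigma$ if some probability space carries a copy
  of it and a Brownian motion $W$ with covariance $\Sigma$ such that
  \[
    X_n = W_n + o\bigl(\sqrt{n\log\log n}\bigr) \qquad\text{almost surely.}
  \]
\end{definition}

This is the original form of the principle, due to Strassen~\cite{S64}. It transfers the
law of the iterated logarithm, and its functional version, from $W$ to $(X_n)$.

Let $T$ be a smooth map of a compact manifold with an SRB or absolutely continuous
invariant measure $\mu$. Let $v_n=\sum_{k<n}v\circ T^k$ be the Birkhoff sums of a centered
H\"older observable. We prove that $v_n$ satisfies the ASIP as soon as $\mu$ has
exponential decay of correlations. No further information on the dynamics is needed.

Proofs of the ASIP for dynamical systems start from more structure than this. Denker and
Philipp~\cite{DP84} use symbolic dynamics. Melbourne and Nicol~\cite{MN05,MN09} use the towers
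of Young~\cite{Y98}. Dolgopyat~\cite{D04} uses partial hyperbolicity together with
equidistribution of unstable leaves, and Gou\"ezel~\cite{G10} a decoupling of characteristic
functions which is typically supplied by a spectral gap. Korepanov~\cite{K18b} represented
systems with a Young tower as factors of Markov shifts and, building on~\cite{BLW14}, reduced
the error to $o(n^\eps)$ when the tails are exponential. Cuny, Dedecker, Korepanov and
Merlev\`ede~\cite{CDKM20,CDKM23} sharpened and extended that result.

In these works the same structure gives both mixing and the ASIP, so it is natural to ask
whether mixing alone is enough. This belongs to the general problem, posed by Dolgopyat, Dong,
Kanigowski and N\'andori~\cite{DDKN22}, of deciding which statistical properties of a smooth
system imply others. The closest result is that of Dolgopyat, Kanigowski and Rodriguez
Hertz~\cite{DKR24}: a diffeomorphism which is exponentially mixing for a smooth measure is
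Bernoulli. They point out that their method gives no quantitative multiple mixing, because
the multiplicative ergodic theorem comes with no rate. From summability of correlations one gets
the classical bound $v_n=O(\sqrt n(\log n)^{3/2+\eps})$ of G\'al and Koksma~\cite{GK50}.
We know of no earlier result which gives even $v_n=O(\sqrt{n\log\log n})$ under our assumptions.

The law of the iterated logarithm depends on events of probability about $1/\log n$, so errors
which merely tend to zero are too large. They have to be summable along $n=2^j$.
We reach summability in three steps.
\begin{itemize}
  \item Time windows at different dyadic scales are almost pairwise independent. The second
    Borel--Cantelli lemma therefore turns almost sure convergence of Lyapunov exponents into
    a summable bound on their deviations.
  \item We build a Markov chain on small, nearly unstable discs. Comparing laws of large
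    numbers for the chain and for $\mu$, we transfer the Markov property to $\mu$. This yields
    a Gaussian approximation of $v_{2^j}$ whose failure probabilities have a summable power.
  \item Rare events cannot occur in large clusters. This is what allows us to work with a
    summable power in place of summability.
\end{itemize}

\begin{remark}
  We obtain no polynomial rate $o(n^{1/2-\eps})$, and we do not know whether one holds in
  this generality. When a tower with exponential tails is available, the rates
  in~\cite{K18b,CDKM20,CDKM23} are far better than ours.
\end{remark}

\begin{remark}
  Several ideas are borrowed. The plan of coupling a Markov model of the system with a Brownian
  motion follows~\cite{K18b}. From~\cite{DKR24} we take the comparison of exponentially close
  unstable discs over a finite time, in which subexponential growth in the central directions
  loses to exponential mixing. Our measures on discs are a version of standard pairs~\cite{D04}.
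  Condition~\eqref{eq:reg2} is of the type used in the avalanche principle~\cite{GS01}, and
  inequality~\eqref{eq:HJ} is modelled on that of Hoffmann-J{\o}rgensen~\cite{HJ74}.
  Changes of initial measure in the ASIP, as in Subsection~\ref{sec:change}, were studied
  in~\cite{K18a}.
\end{remark}

\section{Statement of the results}

Let $M$ be a compact connected Riemannian manifold without boundary, of dimension $d\ge1$.
Let $T\colon M\to M$ be a $C^{1+\alpha}$ map, $0<\alpha\le1$, which preserves a Borel
probability measure $\mu$. We write $\mu(\phi)=\int\phi\,d\mu$, and $\|\phi\|_\eta$ for the
sum of the supremum norm and the $\eta$-H\"older constant of $\phi$.

The measure $\mu$ is \emph{exponentially mixing} if there are $s\in\bN$ and $C,c>0$ such that
\begin{equation}
  \label{eq:EM}
  |\Cov(\phi,\psi\circ T^n)|\le Ce^{-cn}\|\phi\|_{C^s}\|\psi\|_{C^s}
  \qquad\text{for all } n\ge0 \text{ and } \phi,\psi\in C^s(M).
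\end{equation}
By mollification, \eqref{eq:EM} then holds with any of the norms $\|\cdot\|_\eta$ and other
constants. In particular all powers of $T$ are ergodic. If $v\colon M\to\bR^D$ is H\"older and
$\mu(v)=0$, then the limit
\[
  \Sigma=\lim_{n\to\infty} n^{-1}\mu\bigl(v_nv_n^{\mathsf T}\bigr)
\]
exists. It may be degenerate.

An invariant measure of a diffeomorphism is an \emph{SRB measure} if it has a positive Lyapunov
exponent and its conditional measures on local unstable manifolds are absolutely continuous.

\begin{theorem}
  \label{thm:main}
  Let $\mu$ be exponentially mixing. Assume that either
  \begin{enumerate}[label=(\Alph*)]
    \item $\mu$ is absolutely continuous with respect to volume, or
    \item $T$ is a diffeomorphism and $\mu$ is an SRB measure.
  \end{enumerate}
  Then for every H\"older $v\colon M\to\bR^D$ with $\mu(v)=0$, the process $v_n$ on $(M,\mu)$
  satisfies the ASIP with covariance $\Sigma$.
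\end{theorem}

In case (A) the map may be noninvertible and have critical points, and the density need only be
integrable. Strassen's law for Brownian motion~\cite{S64} gives the following consequence.

\begin{corollary}
  Under the same assumptions, for $\mu$-almost every point the linearly interpolated functions
  $t\mapsto v_{nt}/\sqrt{2n\log\log n}$ are relatively compact in $C([0,1],\bR^D)$. Their limit
  points are the functions $\Sigma^{1/2}g$ with $g$ absolutely continuous, $g(0)=0$ and
  $\int_0^1|g'|^2\le1$. In particular, for $D=1$,
  \[
    \limsup_{n\to\infty}\frac{v_n}{\sqrt{2n\log\log n}}=\sqrt\Sigma
    \qquad\text{almost surely.}
  \]
\end{corollary}

\begin{remark}
  Let $T_t$ be a $C^{1+\alpha}$ flow with an exponentially mixing SRB or absolutely continuous
  measure. Applying Theorem~\ref{thm:main} to $T_1$ and $\int_0^1v\circ T_s\,ds$ gives the ASIP
  for $\int_0^tv\circ T_s\,ds$.
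\end{remark}

The geometric assumption on $\mu$ cannot be dropped, and a central limit theorem is no
substitute for it.

\begin{theorem}
  \label{thm:example}
  Let $T$ be a diffeomorphism with a hyperbolic set on which it is conjugate to the full shift on
  two symbols. There are an exponentially mixing invariant measure and a smooth centered
  $v\colon M\to\bR$ with $\Sigma=1$ such that $v_n/\sqrt n$ converges to $\cN(0,1)$ in
  distribution and with all moments, but $v_n$ does not satisfy the ASIP with variance $1$.
\end{theorem}

Section~\ref{sec:chain} describes the Markov chain and lists its properties in
Theorem~\ref{thm:chain}. These are established in Section~\ref{sec:chainproof}.
Section~\ref{sec:mainproof} derives Theorem~\ref{thm:main}, and Appendix~\ref{sec:example}
contains the example.

\section{Markov chains on graphs}
\label{sec:chain}

Until the end of Section~\ref{sec:mainproof} we work under the assumptions of
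Theorem~\ref{thm:main}, and we fix $\eta\le\alpha$ with $\|v\|_\eta<\infty$. Unless stated
otherwise, constants $A$ and $C$ depend only on $T$, $\mu$, $v$, and may change from line to line.
For numbers or measures, $x=e^{\pm\eps}y$ means $e^{-\eps}y\le x\le e^{\eps}y$. We write
\[
  \|P-P'\|=\sup_E|P(E)-P'(E)|
  \qquad\text{and}\qquad
  \beta(X,Y)=\bE\|\Law(Y\mid X)-\Law(Y)\|.
\]
We use exponential mixing in the following form. For each $A\ge1$ there is $B_A\in\bN$ such
that for all real $\ell\ge1$,
\begin{equation}
  \label{eq:mix}
  |\Cov(\phi,\psi\circ T^n)|\le e^{-A\ell}
  \qquad\text{if }\ \|\phi\|_\eta,\|\psi\|_\eta\le e^{A\ell}\ \text{ and }\ n\ge B_A\ell.
\end{equation}

\subsection{Regular points}

Let $\Delta_k^n(x)=\|\wedge^kDT^n(x)\|$. By Kingman's theorem, $n^{-1}\log\Delta_k^n$ converges
almost surely to a constant $\Lambda_k\in[-\infty,\infty)$, the sum of the $k$ largest Lyapunov
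exponents. Let $u$ be the number of positive exponents. We check in Lemma~\ref{lem:positive} that
$u\ge1$. Thus $\chi=\Lambda_u-\Lambda_{u-1}>0$ and $\Lambda_{u+1}\le\Lambda_u$.

A \emph{scale} $\ell$ is a sufficiently large power of two, and $\sum_\ell$ denotes a sum over
scales. Most objects below depend on the scale, which we show as a subscript when needed. Put
\[
  f=T^\ell,\qquad \delta=1/\lceil e^{\chi\ell/20}\rceil.
\]
Let $s_1\ge s_2\ge\cdots$ denote singular values, with $s_{d+1}=0$. Given $\kappa=\kappa_\ell$, a
point $x$ is \emph{regular} at scale $\ell$ if
\begin{gather}
  s_u(Df(x))\ge\delta^{-10},\qquad s_{u+1}(Df(x))\le\kappa,
  \label{eq:reg1}\\
  \Delta_u^{\ell+\ell'}(x)\ge\kappa^{-1}\Delta_u^\ell(x)\,\Delta_u^{\ell'}(fx)
  \qquad\text{for }\ell'=\ell\text{ and }\ell'=2\ell.
  \label{eq:reg2}
\end{gather}

\begin{lemma}
  \label{lem:regular}
  There is a nondecreasing sequence $\kappa_\ell\to\infty$ with $\log\kappa_\ell=o(\ell)$ such that
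  $\sum_\ell\mu\{x: x\text{ is not regular at scale }\ell\}<\infty$.
\end{lemma}

The proof is in Subsection~\ref{sec:exponents}. We fix such a sequence and put $\theta=\kappa^3$.
Every fixed power of $\kappa$ is $o(1/\delta)$; we use this without comment.

\subsection{Boxes}

Let
\[
  r=e^{-A_0\ell},\qquad \rho=\delta^7r,\qquad h_i=\delta^{-2i}\rho\quad(i=1,2,3).
\]
By the chain rule, the Lipschitz constant of $f$ and the H\"older constant of $Df$ are at most
$e^{A\ell}$. We fix $A_0$ so large that for every ball of radius $2r$:
\begin{itemize}
  \item $v_\ell$ varies by at most $\delta$ on the ball;
  \item the $f$-image of the ball has diameter at most $\delta$;
  \item $Df$ varies by at most $1$ on the ball, in normal coordinates centered near the ball and
    near its image.
\end{itemize}

Embed $M$ in a Euclidean space and cut it by a cubic grid of mesh $r/C$ into \emph{cells} of
diameter at most $r$. By averaging over translations of the grid, we may arrange that the points
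within distance $2\sqrt d\,\delta r$ of the complement of their cell have measure $O(\delta)$.

In each cell $U$ which contains regular points, choose a regular point $x_U$. Take normal
coordinates $(a,b)\in\bR^u\times\bR^{d-u}$ at $x_U$ in which the \emph{vertical} space $\{a=0\}$ is
spanned by right singular vectors of $Df(x_U)$ for the $d-u$ smallest singular values. Then
\begin{equation}
  \label{eq:vertical}
  \|Df(x)|_{\{a=0\}}\|\le2\kappa\qquad\text{for all }x\in U.
\end{equation}
In these coordinates take three nested grids, of levels $i=1,2,3$. The grid of level $i$ consists
of products $I\times I^{\rm v}$ of half-open cubes, where the \emph{base} $I\subset\bR^u$ has side
$\rho$ and $I^{\rm v}\subset\bR^{d-u}$ has side $h_i$. (If $u=d$, the three grids coincide.)
The \emph{boxes} are the elements of level $3$ contained in $U$, and the elements of levels $1$
and $2$ inside these. The \emph{core} of a box of level $i$ consists of its points with
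$\operatorname{dist}(a,\partial I)\ge\delta\rho$ and
$\operatorname{dist}(b,\partial I^{\rm v})\ge\delta h_i$.

A point is \emph{good} if it is regular and lies in the core of a box of each level. The good
points form a compact set $G$. By averaging over simultaneous translations of the three grids in
each cell, we may arrange that the regular points outside $G$ have measure $O(\delta)$. Hence
\begin{equation}
  \label{eq:q}
  q=q_\ell=\mu(M\setminus G)+\delta
  \qquad\text{satisfies}\qquad \sum_\ell q_\ell<\infty.
\end{equation}
There are at most $e^{A\ell}$ boxes, and for each box $Q$ of level $1$ there is a function
$\phi_Q$ with
\begin{equation}
  \label{eq:bump}
  1_{Q\cap G}\le\phi_Q\le1_Q,\qquad\|\phi_Q\|_\eta\le e^{A\ell}.
\end{equation}
Let $\xi_n^i(x)$ be the box of level $i$ which contains $f^nx$, or the symbol $*$ if there is none.
Note that $\xi_n^i$ determines $\xi_n^{i+1}$.

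\subsection{The chain}

A \emph{graph} in a box $I\times I^{\rm v}$ is a set $\gamma=\{(a,g(a)):a\in I\}$, where
$g\colon I\to I^{\rm v}$ is $2\theta$-Lipschitz. It carries the probability measure $m_\gamma$
under which $a$ is uniform on $I$. The \emph{vertical distance} from a point $(a,b)$ of the box to
$\gamma$ is $|b-g(a)|$. A \emph{state} is a graph in a box of level $1$.

Let $\gamma$ be a state at scale $\ell$ and let $\ell'\in\{\ell,2\ell\}$. Suppose that
$x\in\gamma\cap G_\ell$ and $fx\in G_{\ell'}$, and let $Q'$ be the box of level $1$ and scale $\ell'$
which contains $fx$. We call $\gamma'=f\gamma\cap Q'$ a \emph{successor} of $\gamma$ at scale
$\ell'$, we call $x$ a \emph{witness}, and we put
\[
  p(\gamma,\gamma')=m_\gamma(f^{-1}Q').
\]
Different successors at scale $\ell'$ lie in different boxes, so these numbers add up to at most
$1$. By Theorem~\ref{thm:chain}(a) below, successors are states.

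\begin{definition}
  A \emph{schedule} is a sequence of scales with $\ell_{n+1}\in\{\ell_n,2\ell_n\}$. We put
  $t_n=\ell_0+\dots+\ell_{n-1}$. The associated \emph{chain} $(\gamma_n)$ moves from a state
  $\gamma_n$ at scale $\ell_n$ to its successors at scale $\ell_{n+1}$ with probabilities
  $p(\gamma_n,\cdot)$. With the remaining probability it moves to an absorbing point $\dagger$.
  Its law when started from $\gamma$ is denoted $\bP_\gamma$. When no schedule is mentioned, it is
  the constant one, $\ell_n=\ell$.
\end{definition}

With the uniform distance, the states form a standard Borel space, and the transition
probabilities are Borel. A \emph{path} is a sequence of states, each a successor of the preceding
one. Its \emph{cylinder} is
\[
  [\gamma_0,\dots,\gamma_n]=\{x\in\gamma_0: T^{t_k}x\in\gamma_k\text{ for all }k\le n\}.
\]
Different paths of the same length from $\gamma_0$ have disjoint cylinders. Every $x\in\gamma_0$
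with $T^{t_k}x\in G_{\ell_k}$ for all $k\le n$ belongs to one of them.

For integers $B<R$, the \emph{word} of a point is $\zeta=(\xi_B^3,\dots,\xi_{R-1}^3)$. The word of
the chain, also denoted $\zeta$, lists the boxes of level $3$ containing
$\gamma_B,\dots,\gamma_{R-1}$. It is undefined if $\gamma_{R-1}=\dagger$.

\begin{theorem}
  \label{thm:chain}
  \leavevmode
  \begin{enumerate}[label=(\alph*)]
    \item Successors of states are states. For every schedule and every path,
      \[
        m_{\gamma_0}[\gamma_0,\dots,\gamma_n]
        =\exp\Bigl(\pm2\sum_{k<n}\delta_{\ell_k}\Bigr)\prod_{k<n}p(\gamma_k,\gamma_{k+1}).
      \]
    \item At every scale there is a probability measure $\lambda$ on states with
      $\|\mu-\int m_\gamma\,d\lambda(\gamma)\|\le1/10$.
  \end{enumerate}
  Moreover, there is a power of two $B$ such that for each $R>B$ the following holds at all
  scales, with a constant $C_R$.
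  \begin{enumerate}[label=(\alph*),start=3]
    \item Under $\mu$, for all $n\ge0$,
      \[
        \beta\bigl((\xi_0^1,\dots,\xi_n^1),\,\zeta\circ f^n\bigr)\le C_R\sqrt{(n+1)q}.
      \]
    \item There is a union $H$ of boxes of level $1$ with $\mu(M\setminus H)\le C_Rq^{1/4}$ such
      that for every state $\gamma\subset H$,
      \[
        \sum_{w}\bigl(\bP_\gamma(\zeta=w)-\mu(\zeta=w)\bigr)^+\le C_Rq^{1/4}.
      \]
  \end{enumerate}
\end{theorem}

\begin{remark}
  It is essential that $B$ does not depend on $R$. By itself, \eqref{eq:mix} decouples only time
  windows which are much shorter than the gap between them.
\end{remark}

\section{Proof of Theorem~\ref{thm:chain}}
\label{sec:chainproof}

\subsection{Lyapunov exponents}
\label{sec:exponents}

For diffeomorphisms, the first lemma is contained in~\cite{DKR24}.

\begin{lemma}
  \label{lem:positive}
  We have $u\ge1$.
\end{lemma}

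\begin{proof}
  Only case (A) needs an argument. Suppose that $\Lambda_1\le0$ and let $\eps>0$. Choose $m$ and
  $r_0>0$ so that $g(x)=\sup\{\log^+\|DT^m(y)\|:\operatorname{dist}(x,y)\le r_0\}$ has
  $\mu(g)<\eps m$. Apply the ergodic theorem to $g$ and $T^m$. For almost every $x$ and all large
  $n\in m\bN$, it shows that $T^n$ maps the ball of radius $e^{-2\eps n}$ at $x$ into the ball of
  radius $e^{-\eps n}$ at $T^nx$. For almost every $x$ and large $n$, the first ball supports a
  function $\phi\ge0$ with $\mu(\phi)=1$ and Lipschitz norm at most $e^{C\eps n}$. If $\eps$ is small,
  exponential mixing gives $\psi(T^nx)\to\mu(\psi)$ along $m\bN$ for every Lipschitz $\psi$.
  By invariance, $\psi$ is almost surely constant. So $\mu$ is a point mass, contrary to (A).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:regular}]
  We first show that for fixed $k$ and $B'\in\bN$,
  \begin{equation}
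    \label{eq:window}
    n^{-1}\log\Delta_k^n(T^{B'n}x)\to\Lambda_k\qquad\text{almost surely.}
  \end{equation}
  When $\Lambda_k$ is finite, the lower bound follows from
  $\Delta_k^{(B'+1)n}(x)\le\Delta_k^{B'n}(x)\Delta_k^n(T^{B'n}x)$. For the upper bound, let
  $\Lambda>\Lambda_k$. Choose $m$ and a bounded $g\ge\log\Delta_k^m$ with $\mu(g)<\Lambda m$. Up to
  a bounded error, $\log\Delta_k^n(T^{B'n}x)$ is at most the sum of $g(T^{im}x)$ over
  $B'n\le im<(B'+1)n$. By the ergodic theorem this sum is $n\mu(g)/m+o(n)$. This
  proves~\eqref{eq:window}.

  Let $n$ run over either $\{2^j\}$ or $\{3\cdot2^j\}$. Given a real $\Lambda\ne\Lambda_k$, let
  $E_n=\{\Delta_k^n\ge e^{\Lambda n}\}$ if $\Lambda>\Lambda_k$, and
  $E_n=\{\Delta_k^n\le e^{\Lambda n}\}$ otherwise. We claim that
  \begin{equation}
    \label{eq:BC}
    \sum_n\mu(E_n)<\infty.
  \end{equation}
  Take $\Lambda'$ strictly between $\Lambda$ and $\Lambda_k$, with corresponding sets $E_n'$.
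  Since $\|\Delta_k^n\|_\eta\le e^{An}$, there are functions $\phi_n$ with
  $1_{E_n}\le\phi_n\le1_{E_n'}$ and $\|\phi_n\|_\eta\le e^{A'n}$ for some $A'\ge1$. Let
  $Z_n=\phi_n\circ T^{B'n}$ with $B'=2B_{A'}$. By~\eqref{eq:mix},
  $|\Cov(Z_{n'},Z_n)|\le e^{-n}$ for $n'<n$. So the variance of each partial sum of $\sum Z_n$
  exceeds its mean by at most a constant. If $\sum\mu(Z_n)$ diverged, Chebyshev's inequality would
  give $\sum Z_n=\infty$ almost surely. But by~\eqref{eq:window} only finitely many $Z_n$ are
  nonzero. This proves~\eqref{eq:BC}.

  The $k$-th singular value of $Df$ is $\Delta_k^\ell/\Delta_{k-1}^\ell$. Hence~\eqref{eq:BC} and
  the invariance of $\mu$ give the required summability with $\kappa_\ell=e^{\eps\ell}$, for each
  $\eps>0$. It persists if $\eps=\eps_\ell$ tends to zero slowly enough. Finally, replace
  $\kappa_\ell$ by $\max\{\ell,\max_{\ell'\le\ell}\kappa_{\ell'}\}$.
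\end{proof}

\subsection{Images of graphs}

In the next two lemmas $\ell'\in\{\ell,2\ell\}$, $x\in G_\ell$ and $fx\in G_{\ell'}$. The
parameters $\delta',\kappa',\rho',h_i'$ refer to scale $\ell'$. We write $f$ in the coordinates of
the cells containing $x$ and $fx$. Let $L=Df(x)$, with blocks $L_{11},L_{12},L_{21},L_{22}$ relative
to $\bR^u\times\bR^{d-u}$.

\begin{lemma}
  \label{lem:linear}
  We have $\|L_{11}^{-1}\|\le8\kappa\delta^{10}$. If two points in the box of level $3$ containing
  $x$ differ by $(a,b)$, and their images differ by $(a',b')$, then
  \begin{equation}
    \label{eq:cross}
    |a'-L_{11}a|\le3\kappa(|a|+|b|),\qquad
    |a|\le\delta^9(|a'|+|b|),\qquad
    |b'|\le\theta(|a'|+|b|).
  \end{equation}
\end{lemma}

\begin{proof}
  Let $L'=DT^{\ell'}(fx)$ and $\Pi(a,b)=(a,0)$. The coordinates distort norms by a factor
  $1+o(1)$. So $s_u(L)\ge\delta^{-10}/2$, $s_u(L')\ge(\delta')^{-10}/2$, and
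  \[
    \|\wedge^u(L'L)\|\ge(2\kappa)^{-1}\|\wedge^uL'\|\,\|\wedge^uL\|.
  \]
  Evaluating on wedge products of basis vectors and using~\eqref{eq:vertical}, we get
  \[
    \|\wedge^uL-\wedge^u(L\Pi)\|\le C\kappa\|\wedge^{u-1}L\|
    =C\kappa\|\wedge^uL\|/s_u(L)\le\delta^9\|\wedge^uL\|.
  \]
  In the same way $\|\wedge^uL'-\wedge^u(L'\Pi)\|\le\delta^9\|\wedge^uL'\|$. Therefore
  \[
    \|\wedge^uL'\|\,|\det L_{11}|\ge\|\wedge^u(L'\Pi L\Pi)\|
    \ge(4\kappa)^{-1}\|\wedge^uL'\|\,\|\wedge^uL\|,
  \]
  that is, $|\det L_{11}|\ge(4\kappa)^{-1}\|\wedge^uL\|$. It follows that
  \[
    \|L_{11}^{-1}\|=\|\wedge^{u-1}L_{11}\|/|\det L_{11}|\le4\kappa/s_u(L)\le8\kappa\delta^{10}.
  \]
  By Cramer's rule, each entry of $L_{21}L_{11}^{-1}$ is, up to sign, a $u\times u$ minor of $L$
  divided by $\det L_{11}$. So $\|L_{21}L_{11}^{-1}\|\le C\kappa$.

  On the box $\|Df-L\|\le1$. With~\eqref{eq:vertical}, this gives $a'=L_{11}a+e_1$ and
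  $b'=L_{21}a+e_2$, where $|e_1|,|e_2|\le3\kappa(|a|+|b|)$. This is the first inequality
  in~\eqref{eq:cross}. The other two follow, in turn, from $a=L_{11}^{-1}(a'-e_1)$ and
  $b'=L_{21}L_{11}^{-1}(a'-e_1)+e_2$.
\end{proof}

\begin{lemma}
  \label{lem:graph}
  Let $Q\ni x$ and $Q'\ni fx$ be the boxes of level $i$ at scales $\ell$ and $\ell'$. Let $\gamma$
  be a graph in $Q$ at vertical distance $\tau$ from $x$, where $4\theta\tau\le\delta'h_i'$. Then
  $\gamma'=f\gamma\cap Q'$ is a graph in $Q'$ at vertical distance at most $2\theta\tau$ from $fx$,
  and
  \[
    f_*\bigl(m_\gamma|_{f^{-1}Q'}\bigr)=e^{\pm\delta}c(x)\,m_{\gamma'},
    \qquad\text{where } c(x)=(\rho'/\rho)^u/|\det L_{11}|.
  \]
\end{lemma}

\begin{proof}
  Let $I$ and $I'$ be the bases of $Q$ and $Q'$. Let $\gamma$ be the graph of $g$, and let
  $\varphi(a)$ be the first coordinate of $f(a,g(a))$. For two points of $\gamma$ we have
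  $|b|\le2\theta|a|$, so Lemma~\ref{lem:linear} gives
  \[
    |L_{11}^{-1}a'-a|\le\delta^9|a|,\qquad |b|\le|a'|,\qquad |b'|\le2\theta|a'|.
  \]
  Thus $L_{11}^{-1}\varphi$ differs from the identity by a $\delta^9$-Lipschitz map. So $\varphi$
  is injective, with Jacobian $e^{\pm\delta}|\det L_{11}|$ almost everywhere.

  Write $x=(a_0,b_0)$ and $fx=(a_1,b_1)$. Since $x$ is in the core, $I$ contains the open ball of
  radius $\delta\rho$ at $a_0$. Hence $\varphi(I)$ contains the ball of radius $\delta^{-8}\rho/2$
  at $\varphi(a_0)$. Also $|\varphi(a_0)-a_1|\le3\kappa\tau\le\delta^{-7}\rho$. Therefore
  $\varphi(I)\supset I'$, and the part of $f\gamma$ over $I'$ is the graph of a $2\theta$-Lipschitz
  function $g'$.

  Apply~\eqref{eq:cross} to $x$ and the point of $\gamma$ over $\varphi^{-1}(a_1)$. Here $a'=0$, so
  $|a|\le\delta^9|b|$. As $|b|\le\tau+2\theta|a|$, we get $|b|\le2\tau$, and then
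  $|g'(a_1)-b_1|\le2\theta\tau$. Throughout $I'$,
  \[
    |g'-b_1|\le2\theta\tau+2\theta\sqrt d\,\rho'<\delta'h_i'.
  \]
  Since $fx$ is in the core of $Q'$, the graph of $g'$ lies in $Q'$, and so it equals $\gamma'$.
  The formula for the measures is the change of variables $\varphi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:chain}(a)]
  Apply Lemma~\ref{lem:graph} to a witness, with $i=1$ and $\tau=0$. It shows that $\gamma'$ is a
  state and $p(\gamma,\gamma')=e^{\pm\delta}c(x)$. Thus
  $f_*(m_\gamma|_{f^{-1}\gamma'})=e^{\pm2\delta}p(\gamma,\gamma')m_{\gamma'}$, and the claim follows
  by induction.
\end{proof}

The next lemma compares the futures of nearby states. Nothing is assumed about the regularity of
the points of the second state.

\begin{lemma}
  \label{lem:compare}
  Fix $R$, and let $\ell$ be large depending on $R$. Let $i\in\{1,2\}$, and let
  $\gamma,\tilde\gamma$ be states in the same box of level $i$. For all boxes $Q_0,\dots,Q_{R-1}$ of
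  level $i+1$,
  \[
    \bP_\gamma(\gamma_k\subset Q_k\text{ for all }k<R)
    \le e^{4R\delta}\,m_{\tilde\gamma}(\xi_k^{i+1}=Q_k\text{ for all }k<R).
  \]
\end{lemma}

\begin{proof}
  Let $E$ be the event on the right. We may assume that there is a path from $\gamma$ with
  $\gamma_k\subset Q_k$ for $k<R$. Fix one, with witnesses $x_k\in\gamma_k$ for $k<R-1$. Starting
  from $\tilde\gamma_0=\tilde\gamma$, apply Lemma~\ref{lem:graph} at level $i+1$ with the points
  $x_0,x_1,\dots$ in turn, to obtain graphs $\tilde\gamma_k$ in $Q_k$.

  To justify this, let $\tau_k$ be the vertical distance from $x_k$ to $\tilde\gamma_k$. Then
  $\tau_0\le\sqrt d\,h_i$. Both $fx_k$ and $x_{k+1}$ lie on $\gamma_{k+1}$, so
  $\tau_{k+1}\le2\theta\tau_k+4\theta\sqrt d\,\rho$. Hence $\tau_k\le(6\theta)^R\sqrt d\,h_i$, and for
  large $\ell$ the condition $4\theta\tau_k\le\delta h_{i+1}=h_i/\delta$ holds at each step.

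  We conclude that $m_{\tilde\gamma}(E)=e^{\pm R\delta}\prod_kc(x_k)$. The same holds with $\gamma$
  in place of $\tilde\gamma$. By Theorem~\ref{thm:chain}(a), the probability on the left is at most
  $e^{2R\delta}m_\gamma(E)$, and the result follows.
\end{proof}

\subsection{The initial distribution}

\begin{proof}[Proof of Theorem~\ref{thm:chain}(b)]
  We use the one-sided multiplicative ergodic theorem~\cite{R79}, which allows noninvertible
  matrices. For almost every $x$, the span of the right singular vectors of $DT^n(x)$ for the $d-u$
  smallest singular values converges to the space $F(x)$ of vectors with nonpositive exponent.

  We can write $\mu=\int\mu_V\,d\sigma(V)$, where $\sigma$ is a probability measure, each $V$ is an
  embedded open $C^1$ disc of dimension $u$, $\mu_V$ is an absolutely continuous probability measure
  on $V$, and $V$ is transverse to $F(x)$ at $\mu_V$-almost every $x$. In case (B) take local
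  unstable manifolds. In case (A), split $M$ modulo a null set into finitely many Borel sets, each
  lying in a chart in which some fixed coordinate $u$-plane is transverse to $F(x)$, and use
  Fubini's theorem.

  Sample $V$ from $\sigma$ and then $x$ from $\mu_V$. By~\eqref{eq:q}, almost surely $x$ is good at
  all large scales. Let $Q$ be its box of level $1$. By~\eqref{eq:reg1} and~\eqref{eq:vertical}, the
  vertical space at $x$ tends to $F(x)$ as $\ell\to\infty$. So near $x$ the disc $V$ is a graph over
  the $a$-coordinate, with slope bounded independently of $\ell$. Since $x$ is in the core of $Q$ and
  $\rho=o(\delta h_1)$, the set $\gamma=V\cap Q$ is a state for all large $\ell$.

  The tangent planes of $\gamma$ vary by $o(1)$. Its diameter is $O(\rho)$ and its volume is at least
  $\rho^u/2$. Almost surely $x$ is a Lebesgue point of the density of $\mu_V$ at which this density
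  is positive, and then $\|\mu_V(\,\cdot\mid Q)-m_\gamma\|\to0$. Let $\lambda$ be the law of $\gamma$,
  where we use a fixed state whenever $Q$ does not exist or $V\cap Q$ is not a state. By dominated
  convergence, $\|\mu-\int m_\gamma\,d\lambda\|\to0$ as $\ell\to\infty$.
\end{proof}

\subsection{From the chain to the invariant measure}

The last argument gives no rate. The following lemma nevertheless transfers estimates from the
chain to $\mu$ with an error controlled by $q$.

\begin{lemma}
  \label{lem:transfer}
  Let $N\ge1$ and let $\Phi$ be a function of $(\xi_0^1,\dots,\xi_N^1)$ with $|\Phi|\le1$. Let
  $\hat\Phi$ be the same function of the boxes containing $\gamma_0,\dots,\gamma_N$ if
  $\gamma_N\ne\dagger$, and let $\hat\Phi=-1$ otherwise. If $\eps\ge0$ and
  $\bE_\gamma\hat\Phi\le\eps$ for every state $\gamma$, then $\mu(\Phi)\le\eps+C\sqrt{Nq}$.
\end{lemma}

\begin{proof}
  Let $K=\lfloor1/(40Nq)\rfloor$. We may assume that $K\ge1$. Two points of
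  $\bigcap_{k\le N}f^{-k}G$ with different $(\xi_0^1,\dots,\xi_N^1)$ are at distance at least
  $e^{-AN\ell}$. So $\Phi$ agrees on this set with a Lipschitz function
  $\tilde\Phi\colon M\to[-1,1]$ such that $\|\tilde\Phi\|_\eta\le e^{AN\ell}$. We have
  $|\mu(\tilde\Phi)-\mu(\Phi)|\le4Nq\le1/K$. By~\eqref{eq:mix}, the variance of
  $\sum_{k<K}\tilde\Phi\circ f^{kN}$ is at most $CK$.

  Consequently, with $\mu$-probability at least $9/10$, the points $x,fx,\dots,f^{KN}x$ are all good
  and
  \[
    \frac1K\sum_{k<K}\Phi(f^{kN}x)\ge\mu(\Phi)-CK^{-1/2}.
  \]
  By Theorem~\ref{thm:chain}(b), this event has $m_\gamma$-measure at least $8/10$ for some state
  $\gamma$. Let $Y=K^{-1}\sum_{k<K}\hat\Phi(\gamma_{kN},\dots,\gamma_{(k+1)N})$. Since
  $2KN\delta\le1/20$, Theorem~\ref{thm:chain}(a) gives
  \[
    \bP_\gamma\bigl(Y\ge\mu(\Phi)-CK^{-1/2}\bigr)\ge1/2.
  \]
  By the Markov property, $Y$ is at most $\eps$ plus an average of $K$ martingale differences, each
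  of variance at most $1$. So $\bP_\gamma(Y\le\eps+2K^{-1/2})\ge3/4$. The two events intersect, which
  proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:chain}(c) and (d)]
  By~\eqref{eq:mix} and~\eqref{eq:bump}, there is a power of two $B$ such that
  $\sum_{Q,Q'}|\Cov(\phi_Q,\phi_{Q'}\circ f^B)|\le\delta$ at all scales. As
  $\mu(\sum_Q\phi_Q)\ge1-q$, this gives
  \begin{equation}
    \label{eq:boxmix}
    \beta(\xi_0^1,\xi_B^1)\le Cq.
  \end{equation}
  Fix $R>B$. By increasing $C_R$ we may assume that $\ell$ is large enough for
  Lemma~\ref{lem:compare}.

  Let $i\in\{1,2\}$ and $\omega=(\xi_0^{i+1},\dots,\xi_{R-1}^{i+1})$. In each box $Q$ of level $i$
  choose a state $\gamma_Q$, and let $\pi_Q$ be the law of $\omega$ under $m_{\gamma_Q}$. Choose the
  probability measure $\pi_*$ arbitrarily. Put $\cP_n=(\xi_0^1,\dots,\xi_n^1)$. We claim that under
  $\mu$,
  \begin{equation}
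    \label{eq:markov}
    \bE\bigl\|\Law(\omega\circ f^n\mid\cP_n)-\pi_{\xi_n^i}\bigr\|\le C_R\sqrt{(n+1)q}.
  \end{equation}
  The left side equals $\mu(\Phi)$, where $\Phi=1_E(\omega\circ f^n)-\pi_{\xi_n^i}(E)$ for a suitable
  set $E$ depending on $\cP_n$. Define $\hat\Phi$ with $N=n+R-1$.

  Condition the chain on a path $\gamma_0,\dots,\gamma_n$, and let $Q$ be the box of level $i$
  containing $\gamma_n$. Let $P$ be the conditional law of the boxes of level $i+1$ containing
  $\gamma_n,\dots,\gamma_N$, restricted to $\{\gamma_N\ne\dagger\}$. Denote its total mass by $1-z$.
  Lemma~\ref{lem:compare} says that $P\le e^{4R\delta}\pi_Q$. So the conditional expectation of
  $\hat\Phi$ is
  \[
    P(E)-(1-z)\pi_Q(E)-z\le P(E)-\pi_Q(E)\le e^{4R\delta}-1.
  \]
  If $\gamma_n=\dagger$, then $\hat\Phi=-1$. Now~\eqref{eq:markov} follows from
  Lemma~\ref{lem:transfer}.

  Write $\approx$ when the expected distance between two random laws is at most
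  $C_R\sqrt{(n+1)q}$. Use~\eqref{eq:markov} with $i=1$, once at time $n$ and once at time $0$, the
  latter shifted by invariance of $\mu$. Together with~\eqref{eq:boxmix}, this gives
  \[
    \Law(\xi_{n+B}^2\mid\cP_n)\approx\Law(\xi_{n+B}^2\mid\xi_n^1)\approx\Law(\xi_0^2).
  \]
  By~\eqref{eq:markov} with $i=2$ at time $n+B$, we have
  $\Law(\zeta\circ f^n\mid\cP_{n+B})\approx\pi'_{\xi_{n+B}^2}$, where $\pi'_Q$ is the marginal of
  $\pi_Q$ on the first $R-B$ symbols. Taking conditional expectations given $\cP_n$, we obtain
  \[
    \Law(\zeta\circ f^n\mid\cP_n)\approx\bE\pi'_{\xi_0^2}.
  \]
  The right side is not random, so (c) follows.

  For a box $Q$ of level $1$, let $e(Q)$ be the distance between the laws of $\zeta$ under
  $m_{\gamma_Q}$ and under $\mu$. By~\eqref{eq:markov} with $i=1$, $n=0$, and (c) with $n=0$,
  \[
    \sum_Q\mu(Q)e(Q)\le C_Rq^{1/2}.
  \]
  Let $H$ be the union of the boxes with $e(Q)\le q^{1/4}$. Then $\mu(M\setminus H)\le C_Rq^{1/4}$.
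  For every state $\gamma\subset Q$, Lemma~\ref{lem:compare} gives
  $\bP_\gamma(\zeta=w)\le e^{4R\delta}m_{\gamma_Q}(\zeta=w)$. This proves (d).
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
\label{sec:mainproof}

Let
\[
  \Psi(n)=\sqrt{n\log(3+\log_2n)}
  \qquad\text{and}\qquad
  v_n^*=\max_{0\le s\le t\le n}|v_t-v_s|.
\]
We have to reach the error $o(\Psi(n))$. Note that $\Psi(n/K)\le K^{-1/2}\Psi(n)$ for $1\le K\le n$.

We use three standard coupling results, enlarging probability spaces as needed.
\begin{enumerate}[label=(C\arabic*)]
  \item (Berbee~\cite{B79}.) Given random variables $\zeta_0,\dots,\zeta_{K-1}$ with finitely many
    values, there are independent $\zeta_k^*$, distributed as $\zeta_k$, with
    $\bP(\zeta_k\ne\zeta_k^*)\le\beta((\zeta_0,\dots,\zeta_{k-1}),\zeta_k)$.
  \item (Yurinskii, see~\cite[Chapter~10]{P02}.) A finite sum $S=\sum_kY_k$ of independent centered
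    vectors in $\bR^D$ can be coupled with a centered Gaussian vector $Z$ of the same covariance so
    that $\bP(|S-Z|>1)\le C_D(\sum_k\bE|Y_k|^3)^{1/2}$.
  \item (Exact coupling, see~\cite[Chapter~4]{T00}.) Two random sequences in $\bR^D$ whose laws agree
    on the tail sigma algebra can be coupled so that almost surely they differ in only finitely many
    terms.
\end{enumerate}

\subsection{Clusters of rare events}
\label{sec:clusters}

This subsection uses exponential mixing but neither (A) nor (B). In the first lemma it is important
that $J$ does not depend on $K$.

\begin{lemma}
  \label{lem:cluster}
  For all $A\ge1$ and $N\in\bN$ there is $J\in\bN$ with the following property. If $n,K\in\bN$ and
  $\phi\colon M\to[0,1]$ satisfies $\|\phi\|_\eta\le e^{An}$, then
  \[
    \mu\bigl(\#\{0\le i<K:\phi\circ T^{in}=1\}\ge J\bigr)\le K^N\bigl(\mu(\phi)^N+Ne^{-n}\bigr).
  \]
\end{lemma}

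\begin{proof}
  Let $e^{A_T}\ge1$ be a Lipschitz constant of $T$. Put $A'=N(A+A_T)$ and $B'=B_{A'}$. Call a sequence
  of integers $i_1,\dots,i_N$ \emph{lacunary} if each $i_{k+1}$ is at distance at least
  $B'(1+\diam\{i_1,\dots,i_k\})$ from $\{i_1,\dots,i_k\}$.

  We claim that every finite set $E$ of at least $J=(8B')^{N-1}$ integers contains a lacunary
  sequence of length $N$. We argue by induction on the length, with $B'$ fixed. For $N\ge2$ let
  $s=\diam E\ge7B'$, and cut the convex hull of $E$ into $8B'$ equal intervals. One of them contains
  at least $(8B')^{N-2}$ points of $E$, hence a lacunary sequence of length $N-1$. One of the extreme
  points of $E$ is at distance at least $7s/16\ge B'(1+s/(8B'))$ from this interval. Appending it
  proves the claim.

  Let $i_1,\dots,i_N\ge0$ be lacunary, and put $s_k'=1+\diam\{i_1,\dots,i_k\}$. The product
  $\prod_{j\le k}\phi\circ T^{i_jn}$ has the form $\Phi\circ T^{in}$, where
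  $i=\min_{j\le k}i_j$ and $\|\Phi\|_\eta\le e^{A's_k'n}$. Since $|i_{k+1}-i|\ge B's_k'$, its
  covariance with $\phi\circ T^{i_{k+1}n}$ is at most $e^{-n}$, by~\eqref{eq:mix}. Hence
  $\mu(\prod_{j\le N}\phi\circ T^{i_jn})\le\mu(\phi)^N+Ne^{-n}$. Now sum over the lacunary sequences in
  $[0,K)$.
\end{proof}

Let
\[
  P_j(x)=\mu\bigl(|v_{2^j}|>x2^{j/2}\bigr)
  \qquad\text{and}\qquad
  S_j(p,y)=\sup_{x\ge y}x^pP_j(x).
\]
These numbers are finite because $v$ is bounded. By Chebyshev's inequality, $S_j(2,0)\le C$.

\begin{lemma}
  \label{lem:recursion}
  For all $p>2$ and $N\in\bN$ there are $k\in\bN$ and $C'>0$ such that for $j\ge2k+2$ and $y\ge1$,
  \[
    S_{j+2k}(p,y)\le\tfrac12S_j(p,y)+C'S_j\bigl(p/N,\,2^{-k-2}y\bigr)^N+C'2^{-j}.
  \]
\end{lemma}

\begin{proof}
  Let $n=2^j$. For $t\ge1$ there is $\phi\colon M\to[0,1]$ equal to $1$ where $|v_n|\ge t$ and to $0$
  where $|v_n|\le t/2$, with $\|\phi\|_\eta\le e^{An}$. Take $J$ from Lemma~\ref{lem:cluster}, and
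  choose $K=4^k$ with $K(2J/\sqrt K)^p\le1/2$.

  If fewer than $J$ of the numbers $|v_n\circ T^{in}|$, $i<K$, reach $t$, and none exceeds $s$, then
  $|v_{Kn}|\le Kt+Js$. For $x\ge1$ take $t=x\sqrt n/(2\sqrt K)\ge1$ and $s=x\sqrt{Kn}/(2J)$. Then
  \begin{equation}
    \label{eq:HJ}
    P_{j+2k}(x)\le KP_j\Bigl(\frac{x\sqrt K}{2J}\Bigr)
    +K^NP_j\Bigl(\frac x{4\sqrt K}\Bigr)^N+NK^Ne^{-n}.
  \end{equation}
  The left side vanishes for $x\ge\sup|v|\,\sqrt{Kn}$. Multiply by $x^p$ and take the supremum over
  the remaining $x\ge y$.
\end{proof}

\begin{corollary}
  \label{cor:moments}
  For every $p<\infty$, the variables $v_n/\sqrt n$ are bounded in $L^p(\mu)$.
\end{corollary}

\begin{proof}
  Lemma~\ref{lem:recursion} with $p=2N\ge4$ and $y=1$ shows that $S_j(2N,1)$ is bounded in $j$. As $N$
  is arbitrary, the claim holds for $n=2^j$. For general $n$, use the binary expansion.
\end{proof}

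\subsection{Gaussian approximation of one sum}

\begin{proposition}
  \label{prop:gauss}
  Let $\eps>0$. For each $j$ one can couple $v_{2^j}$ with $Z_j\sim\cN(0,2^j\Sigma)$ so that
  \[
    \sum_j\bP\bigl(|v_{2^j}-Z_j|>\eps\Psi(2^j)\bigr)^{24}<\infty.
  \]
\end{proposition}

\begin{proof}
  Let $R\ge2B$ be a power of two, to be chosen at the end. In this proof constants may depend on $R$,
  and $j$ is large. By~\eqref{eq:q}, the sequence
  \[
    \bar q_j=j^{-2}+\sum_{\ell\le2^j}2^{-j}\ell\,q_\ell
  \]
  is summable. Let $K=K(j)$ be the largest power of two not exceeding $\bar q_j^{\,-1/6}$. Then
  $K\le j^{1/3}$ and $\sum_jK(j)^{-6}<\infty$. Put $n=2^j$ and $\ell=n/(KR)$, so that
  $q_\ell\le KR\bar q_j\le CK^{-5}$.

  Write $v_n=\sum_{k<K}Y_k+\sum_{k<K}Y_k'$, where
  \[
    Y_k=v_{(R-B)\ell}\circ f^{kR+B},\qquad Y_k'=v_{B\ell}\circ f^{kR}.
  \]
  By Theorem~\ref{thm:chain}(c) and (C1), the words $\zeta\circ f^{kR}$, $k<K$, coincide with
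  independent copies outside an event of probability at most $CK\sqrt{Kq_\ell}\le C/K$. The
  probability that one of them contains $*$ is at most $KRq_\ell\le C/K$. A word without $*$
  determines $Y_k$ up to $R\delta$. For each of the independent words, sample a point from $\mu$
  conditioned on having that word. This produces independent copies $Y_k^*$ of $Y_0$ with
  \[
    \bP\Bigl(\Bigl|\sum_kY_k-\sum_kY_k^*\Bigr|>1\Bigr)\le C/K.
  \]
  By Corollary~\ref{cor:moments}, $\sum_k\bE|Y_k^*/\sqrt n|^3\le CK^{-1/2}$. So (C2) provides a
  standard Gaussian vector $U$ with
  \[
    \bP\Bigl(\Bigl|n^{-1/2}\sum_kY_k-\Sigma_j^{1/2}U\Bigr|>2\Bigr)\le CK^{-1/4},
  \]
  where $\Sigma_j=\Cov(Y_0)/(R\ell)\to(1-B/R)\Sigma$.

  The same argument applies to the $Y_k'$, using Theorem~\ref{thm:chain}(c) at the times $kR-B$, which
  is possible because $R\ge2B$. It gives a standard Gaussian vector $U'$ and matrices
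  $\Sigma_j'\to(B/R)\Sigma$. Let $Z_j=\sqrt n\,\Sigma^{1/2}U$. Outside an event of probability
  $CK^{-1/4}$,
  \[
    n^{-1/2}|v_n-Z_j|\le4+\bigl|(\Sigma_j^{1/2}-\Sigma^{1/2})U\bigr|+\bigl|(\Sigma_j')^{1/2}U'\bigr|.
  \]
  If $R$ is large enough, the right side exceeds $\eps\sqrt{\log j}$ with probability $O(j^{-2})$.
  Since $\sum_jK(j)^{-6}<\infty$, the result follows.
\end{proof}

\begin{proposition}
  \label{prop:tails}
  There is $X\ge1$ such that $\sum_j\mu\bigl(v_{2^j}^*>X\Psi(2^j)\bigr)<\infty$.
\end{proposition}

\begin{proof}
  Let $y_j=X_0\sqrt{\log(j+3)}$ with $X_0\ge1$ large. By Proposition~\ref{prop:gauss} and the Gaussian
  tail bound, $\sum_jP_j(y_j)^{24}<\infty$. Since $S_j(2,0)\le C$, we have
  \[
    S_j(1/12,y_j)\le S_j(1,y_j)\le CP_j(y_j)^{1/2}.
  \]
  Apply Lemma~\ref{lem:recursion} with $p=4$, $N=48$ and $y=2^{k+2}y_j$. The numbers
  $\sigma_j=S_j(4,2^{k+2}y_j)$ satisfy
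  \[
    \sigma_{j+2k}\le\tfrac12\sigma_j+CP_j(y_j)^{24}+C2^{-j}.
  \]
  Hence $\sum_j\sigma_j<\infty$.

  Let $0\le i\le j$. The probability that the sum of $v$ over some dyadic subinterval of $[0,2^j)$ of
  length $2^i$ exceeds $2^{k+2}X_0\Psi(2^j)2^{-(j-i)/8}$ in norm is at most
  \[
    2^{j-i}P_i\bigl(2^{k+2}y_j2^{3(j-i)/8}\bigr)\le2^{-(j-i)/2}\sigma_i.
  \]
  This is summable over all pairs $i\le j$. Every integer subinterval of $[0,2^j)$ is a disjoint union
  of dyadic intervals, at most two of each length. So we may take
  $X=2^{k+3}X_0\sum_{m\ge0}2^{-m/8}$.
\end{proof}

We increase $X$ so that the same summability holds for the oscillation on $[0,2^j]$ of a Brownian
motion with covariance $\Sigma$.

\subsection{Coupling the chain with a Brownian motion}

We use a schedule made of \emph{stages} $j=j_0,j_0+1,\dots$. Stage $j$ has scale $\ell=2^j$ and a
parameter $K=K_j\ge2$, which is a power of two. It consists of $K$ \emph{blocks} of $R=BK^2$ steps
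each. The first $B$ steps of a block form its \emph{gap}. In iterations of $T$, the stage lasts
$n_j=BK^32^j$, a block lasts $R\ell=n_j/K$, and a gap lasts $B\ell=n_j/K^3$. The numbers $j_0$ and
$K_j$ are chosen below.

Start the chain from the distribution $\lambda$ of Theorem~\ref{thm:chain}(b) at scale $2^{j_0}$.
The $R$ states of a block are all at the same scale, so each block has a word $\zeta$, which may be
undefined. With fresh randomness, attach three variables to each block.
\begin{itemize}
  \item Given the first state of the block, couple $\zeta$ maximally with a word $\zeta^*$ which has
    the law of $\zeta$ under $\mu$.
  \item Sample a point $x^*$ from $\mu$ conditioned on having the word $\zeta^*$.
  \item Given $x^*$, sample $Z\sim\cN(0,R\ell\,\Sigma)$, coupled with $v_{R\ell}(x^*)$ as in
    Proposition~\ref{prop:gauss} with $\eps=1/K$.
\end{itemize}
The chain stays Markov with respect to the history which includes the variables of completed blocks.
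Given this history up to the first state of a block, the law of $(x^*,Z)$ is deterministic. So the
vectors $Z$ of different blocks are independent. We interpolate them to a Brownian motion $W$ with
covariance $\Sigma$, whose increment over each block is $Z$.

Say that a block \emph{fails} if one of the following occurs:
\begin{itemize}
  \item its first state lies in $H$, the word $\zeta$ is defined, and $\zeta\ne\zeta^*$;
  \item $|v_{R\ell}(x^*)-Z|>K^{-1}\Psi(R\ell)$;
  \item $|v_{B\ell}(x^*)|>X\Psi(B\ell)$.
\end{itemize}
By Theorem~\ref{thm:chain}(d) and Propositions~\ref{prop:gauss} and~\ref{prop:tails}, the conditional
probability of failure given the history is at most a number $e_j(K)$, where
$\sum_je_j(K)^{24}<\infty$ for each fixed $K$.

Consider five events for stage $j$. The first two concern the chain and the attached variables.
The last three concern the orbit of a point $x$ distributed according to $\mu$.
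\begin{enumerate}[label=(E\arabic*)]
  \item Fewer than $24$ blocks fail.
  \item The oscillation of $W$ over each block is at most $X\Psi(R\ell)$.
  \item $T^{t_n}x\in G_\ell$ at each of the $KR$ steps $n$ of the stage.
  \item $T^{t_n}x\in G_\ell\setminus H$ at fewer than $J$ of these steps.
  \item The oscillation of $t\mapsto v_t(x)$ is at most $X\Psi(R\ell)$ over each block, and at most
    $X\Psi(B\ell)$ over each gap.
\end{enumerate}
Here $J$ comes from Lemma~\ref{lem:cluster} with $N=4$, applied to $\phi=\sum_{Q\not\subset H}\phi_Q$.
The bound $\|\phi\|_\eta\le e^{A\ell}$ is uniform in $K$, so $J$ does not depend on $K$.

For fixed $K$, the probabilities of the complements of these events are summable in $j$. For (E1)
the probability is at most $K^{24}e_j(K)^{24}$. For (E3) it is at most $KRq_\ell$. For (E4) it is at
most $(KR)^4(C_R^4q_\ell+4e^{-\ell})$. For (E2) and (E5), use the choice of $X$ and stationarity.
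Let $\eps_j(K)$ be the sum of the five bounds. It does not depend on the parameters of other stages.

Choose $K_j\to\infty$ with $K_{j+1}\in\{K_j,2K_j\}$, so slowly that $\sum_j\eps_j(K_j)<\infty$.
Then choose $j_0$ with $\sum_{j\ge j_0}\eps_j(K_j)\le1/10$. Since $\delta\le q$, the resulting
schedule satisfies $\sum_n\delta_{\ell_n}\le1/10$.

\begin{proposition}
  \label{prop:piece}
  There is a finite measure on pairs $(x,(W_n)_{n\ge0})$, with $W_0=0$, such that:
  \begin{enumerate}[label=(\roman*)]
    \item the marginal of $x$ is not singular with respect to $\mu$;
    \item the marginal of $(W_{n+1}-W_n)_{n\ge0}$ is absolutely continuous with respect to the law of
      an independent sequence of $\cN(0,\Sigma)$ vectors;
    \item $v_n(x)-W_n=o(\Psi(n))$ almost everywhere.
  \end{enumerate}
\end{proposition}

\begin{proof}
  Let $E$ be the set of points which satisfy (E3)--(E5) at all stages, so that $\mu(E)\ge9/10$.
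  Consider the measure $1_E(x)\,dm_\gamma(x)\,d\lambda(\gamma)$ on pairs $(\gamma,x)$. Its
  $x$-marginal satisfies (i), by Theorem~\ref{thm:chain}(b).

  By (E3), each such pair determines an infinite path with $\gamma_0=\gamma$ and
  $T^{t_n}x\in\gamma_n$ for all $n$. By Theorem~\ref{thm:chain}(a), the induced measure on paths is at
  most $e^{1/5}$ times the law of the chain. This holds first for events depending on finitely many
  steps, and therefore for all events. Attach the variables $\zeta^*,x^*,Z$ and $W$ according to their
  conditional law given the path, as constructed above. The same domination then holds for the path
  together with these variables. This gives (ii). By the Borel--Cantelli lemma, it also shows that
  almost everywhere (E1) and (E2) hold at all large stages.

  Take such a stage. Consider a block which starts in $H$ and does not fail. Then $\zeta=\zeta^*$, and
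  $\zeta$ is also the word of the orbit of $x$ over this block. So outside the gap, the sums of $v$
  along the orbits of $x$ and $x^*$ differ by at most $R\delta\le1$. The increment of $v_t(x)-W_t$
  over the block is therefore at most
  \[
    1+2X\Psi(B\ell)+K^{-1}\Psi(R\ell)\le(2X+2)K^{-3/2}\Psi(n_j).
  \]
  By (E1), (E3) and (E4), there are fewer than $J+24$ other blocks. Over any block or part of a block,
  the increment is at most $2X\Psi(R\ell)\le2XK^{-1/2}\Psi(n_j)$. Hence the oscillation of
  $v_t(x)-W_t$ over stage $j$ is at most $CK_j^{-1/2}\Psi(n_j)$.

  Finally, $2\le n_{j+1}/n_j\le16$. So $\Psi(n_j)$ grows geometrically, and $n_j\le16t$ for all times
  $t$ in stage $j>j_0$. Since $K_j\to\infty$, summing over the stages gives (iii).
\end{proof}

\subsection{Change of measure}
\label{sec:change}

It remains to correct the two marginals in Proposition~\ref{prop:piece}. Properties (ii) and (iii)
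are preserved by the shift $(x,(W_n))\mapsto(Tx,(W_{n+1}-W_1))$, by countable sums of measures, and by
multiplication by a density.

Let $\nu$ be the marginal of $x$. If $\mu(E)>0$, then by ergodicity $\bigcup_kT^{-k}E$ has full
$\mu$-measure, and by (i) it has positive $\nu$-measure. Thus $\mu$ is absolutely continuous with
respect to $\sum_k2^{-k}T_*^k\nu$. Sum the shifted measures with weights $2^{-k}$ and multiply by the
corresponding density, a function of $x$. We obtain a probability measure which satisfies (ii) and
(iii) and under which $x$ has law $\mu$.

By (ii) and Kolmogorov's zero--one law, the law of the increments of $W$ agrees on the tail sigma
algebra with that of an independent $\cN(0,\Sigma)$ sequence. By (C3), we can extend the probability
space by such a sequence which eventually coincides with the increments of $W$. Interpolate its
partial sums to a Brownian motion $W'$. Then $W_n'-W_n$ is eventually constant, so
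$v_n(x)=W_n'+o(\Psi(n))$ almost surely. This proves Theorem~\ref{thm:main}. \qed

\appendix

\section{Proof of Theorem~\ref{thm:example}}
\label{sec:example}

Identify the hyperbolic set with $\{-1,1\}^{\bZ}$, and let $v$ be a smooth extension of the zeroth
coordinate. Let $n_j=(j!)^{10}$. We construct stationary laws $\mu_j$, starting from the uniform
Bernoulli measure $\mu_1$, with two properties:
\begin{enumerate}[label=(\roman*)]
  \item under $\mu_j$, sets of coordinates at distance greater than $30n_j$ are independent;
  \item $\mu_j$ and $\mu_{j-1}$ agree on every union of two intervals of length at most $n_j$.
\end{enumerate}

\emph{Construction.} Suppose that $\mu_{j-1}$ is defined. Write $n=n_j$ and $s=30n_{j-1}<n/2$.
Select integers independently with probability $1/n$. Call a selected integer a \emph{marker} if no
other integer within distance $10n$ is selected. For an integer $a$ and $i=0,1,2$, let $E_{a,i}$ be
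the event that the sum of the coordinates in the interval $a+3in+[0,n)$ exceeds $\sqrt{0.9\,n\log j}$.
As $a$ runs over the markers, these intervals are at mutual distances greater than $2n$. Let
$p_j=\mu_{j-1}(E_{a,i})$ and
\[
  g_a=p_j^{-1}\prod_{i=0}^2\bigl(1_{E_{a,i}}-p_j\bigr),
\]
with $g_a=0$ if $p_j=0$. Then $g_a\ge-1$, $\mu_{j-1}(g_a)=0$ and $\mu_{j-1}(|g_a|)\le8p_j^2$.

Given the markers, define the expectation of a function $F$ of finitely many coordinates to be
\[
  \mu_{j-1}\Bigl(F\prod_a(1+g_a)\Bigr).
\]
The product is over those markers for which each of the three intervals comes within distance $s$ of
the coordinates of $F$. Including a further marker does not change the value, because its $g_a$ has a
centered factor independent of everything else. So the definition is consistent and gives a
probability measure. Let $\mu_j$ be its average over the markers.

An interval of length at most $n$ comes within distance $s$ of at most one of the marked intervals.
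So in (ii) the product is empty, and (ii) holds. The markers relevant to $F$ lie within distance $2n$
of its coordinates. They are determined by the selections within distance $12n$, and
$F\prod_a(1+g_a)$ depends on coordinates within distance $9n$. This gives (i).

\emph{Mixing.} By (ii), the $\mu_j$ converge to a stationary law $\mu$, which agrees with $\mu_j$ on
unions of two intervals of length at most $n_{j+1}$. By (i), under $\mu$ any two intervals of length at
most $m$ and at distance greater than $30m$ are independent. A smooth function is approximated on the
hyperbolic set by a function of $m$ consecutive coordinates with an error exponentially small in $m$.
So $\mu$ is exponentially mixing. By (ii), the coordinates are centered and pairwise independent under
$\mu$ and under each $\mu_j$. Hence $\Sigma=1$.

\emph{Convergence in distribution.} Corollary~\ref{cor:moments} applies to $\mu$. Under $\mu_j$, the
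sums over consecutive intervals of length $n_j$ are $31$-dependent, and each has the same law as under
$\mu$. The Berry--Esseen theorem for finitely dependent variables~\cite{CS04} bounds the Kolmogorov
distance to the normal law by a constant, depending on the range of dependence, times the sum of the
normalized third moments. Thus
\begin{equation}
  \label{eq:BE}
  \sup_x\bigl|\mu_j(v_n>x\sqrt n)-\bP(\cN(0,1)>x)\bigr|\le C\sqrt{n_j/n}
  \qquad\text{for }n\ge n_j.
\end{equation}
In particular $j^{-1/2}\le p_j\le j^{-2/5}$ for large $j$.

Let $n_j\le n<n_{j+1}$, so that $v_n$ has the same law under $\mu$ and $\mu_j$. If
$n/n_j\ge j^{1/10}$, use~\eqref{eq:BE}. Otherwise, the restrictions of $\mu_j$ and $\mu_{j-1}$ to
$[0,n)$ are at total variation distance at most $Cj^{1/10}p_j^2\to0$, and we use~\eqref{eq:BE} for
$\mu_{j-1}$. So $v_n/\sqrt n$ converges in distribution to $\cN(0,1)$. Its moments converge by
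Corollary~\ref{cor:moments}.

\emph{Failure of the ASIP.} Let $F_j$ be the event that $E_{a,0}\cap E_{a,1}\cap E_{a,2}$, defined at
level $j$, occurs for some $a\in[300n_j,301n_j)$. With probability bounded below, this interval
contains a marker $a$. Given the markers, the intersection for such an $a$ has probability
$p_j^3(1+(1-p_j)^3/p_j)\ge p_j^2/2$. So $\mu(F_j)=\mu_j(F_j)\ge c/j$ for large $j$, with $c>0$.

The event $F_j$ depends on the coordinates in $[300n_j,308n_j)$, and the earlier events on those in
$[0,8n_j)$. So the $F_j$ are independent, and almost surely infinitely many of them occur.

Suppose that the ASIP holds with a standard Brownian motion $W$. We have $\log\log n_j\sim\log j$ and
$3\sqrt{0.9}>2.8$. So almost surely, for infinitely many $j$,
\[
  \sup_{300n_j\le a\le301n_j}\ \sum_{i=0}^2\bigl(W_{a+(3i+1)n_j}-W_{a+3in_j}\bigr)
  >2.8\sqrt{n_j\log j}.
\]
Each sum has variance $3n_j$, and by scaling the supremum has mean $O(\sqrt{n_j})$. By the Gaussian
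concentration inequality, this event has probability at most $j^{-2.8^2/6+o(1)}$. As $2.8^2/6>1$,
these probabilities are summable, which is a contradiction. \qed

\end{document}
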